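\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\q}{\mathbf q}

\title{The tame Deligne--Simpson problem for classical groups with arbitrary eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
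\begin{abstract}
We show that Crawley-Boevey's root criterion decides the Deligne--Simpson problem for $\Or_n$ and $\Sp_n$ whenever the expected dimension of the character variety is at least $c_0n$, where $c_0$ is an absolute constant. Nothing is assumed about the eigenvalues, the Jordan forms, the ranks of the local monodromies or the size of $n$. Convolution and anisotropic Higgs bundles reduce the problem to two situations that have no analogue for $\GL_n$: (1) the self-dual Katz algorithm stops outside the fundamental region, or (2) it stops on a face where parity can force the Higgs field to degenerate. In case (1), we use the invariance of semiclassical spectral curves under middle convolution. In case (2), we glue a solution of lower rank to the double of a point of a Dynkin quiver variety.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

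Let $G$ be the isometry group of a nondegenerate $\epsilon$-symmetric form on $\C^n$. Thus $G=\Or_n$ if $\epsilon=1$, and $G=\Sp_n$ if $\epsilon=-1$. Given conjugacy classes $C_1,\dots,C_k$ of $G$, can we choose $A_j\in C_j$ so that
\begin{itemize}
\item $A_1\cdots A_k=1$, and
\item the $A_j$ act irreducibly on $\C^n$?
\end{itemize}

For $\GL_n$ this is the problem of Deligne and Simpson \cite{Si91}. Crawley-Boevey \cite{CB04} conjectured an answer in terms of a Kac--Moody root system, and proved its sufficiency with Shaw \cite{CBS}. Its necessity was recently proved by Crawley-Boevey--Hubery \cite{CBH} and by Shu \cite{Shu}, and then again by Hennecart \cite{Hen}.

The question for other reductive groups is raised in \cite[\S6]{Hen}, and much less is known about it. Bogner--Reiter \cite{BR} classified the rigid solutions in $\Sp_4$. Jakob--Yun \cite{JY} and Kamgarpour--Whitbread \cite{KW} treat versions with an irregular singularity. For $\Or_n$ and $\Sp_n$ with three punctures, Simpson \cite{Si24} and Lennen \cite{Len} bounded the rank of a convolution-minimal character variety in terms of its dimension, but left its nonemptiness open.

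We answer the question as soon as the expected dimension, which is typically of order $n^2$, exceeds a fixed multiple of $n$. As for $\GL_n$, the main difficulty lies in multiplicative relations among the eigenvalues.

\subsection{The root lattice}\label{ss-roots}
A \emph{column} is a pair $(\xi,t)\in\C^*\times\mathbb Z_{>0}$. We consider vectors $\alpha=(n;(\alpha_{j,\xi,t}))$ with finitely many nonzero integer entries, such that $\sum_{\xi,t}\alpha_{j,\xi,t}=n$ for each $1\le j\le k$. We call $n=\rk\alpha$ the rank. The vector of a tuple of conjugacy classes has $\alpha_{j,\xi,t}$ equal to the number of Jordan blocks of $C_j$ with eigenvalue $\xi$ and size at least $t$. Put
\[
\alpha\cdot\beta=(k-2)\rk\alpha\,\rk\beta-\sum\alpha_{j,\xi,t}\beta_{j,\xi,t},\qquad
\q^\alpha=\prod\xi^{\alpha_{j,\xi,t}},\qquad p(\alpha)=1+\tfrac12\alpha^2 .
\]
For each $j$, order a large finite set of columns so that $(\xi,t)$ precedes $(\xi,t+1)$. We then obtain the root lattice of a star-shaped quiver, and $\alpha\cdot\beta$ is \emph{minus} the Cartan form. The central simple root has rank one and is supported on the first columns. The other simple roots have rank zero and entries $-1,+1$ on two consecutive columns.

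Let $R_\q^+$ be the set of positive roots with $\q^\alpha=1$. Let $\Sigma_\q$ be the set of $\alpha\in R^+_\q$ such that $p(\alpha)>\sum p(\beta_i)$ for every nontrivial decomposition $\alpha=\sum\beta_i$ in $R^+_\q$.

\begin{Thm}[\cite{CBS,CBH,Shu}]\label{thm-GL}
A tuple of conjugacy classes of $\GL_n$ contains an irreducible solution if and only if its vector lies in $\Sigma_\q$.
\end{Thm}

\subsection{The main theorem}
An \emph{$\epsilon$-datum} is the vector $\alpha$ of a tuple of conjugacy classes of $G$ with $\q^\alpha=1$. It determines the classes. The Jordan forms that occur are those which are invariant under the involution $D:(\xi,t)\mapsto(\xi^{-1},t)$ and satisfy the \emph{parity condition}: blocks with eigenvalue $\pm1$ and size $t$ have even multiplicity if $(-1)^t=\epsilon$. We call $\alpha$ \emph{solvable} if the opening question has a positive answer, and we put
\[
d(\alpha)=\sum_j\dim C_j-2\dim G .
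\]

\begin{ThmA}\label{ThmA}
There is an absolute constant $c_0$ with the following property. An $\epsilon$-datum $\alpha$ of rank $n$ with $d(\alpha)\ge c_0n$ is solvable if and only if $\alpha\in\Sigma_\q$.
\end{ThmA}

In \S\ref{s-app} we deduce a criterion for solutions that lie in no proper parabolic subgroup, which is the formulation of \cite[\S6]{Hen}.

\begin{Rem}
The constant is effective, and we do not optimise it. The range $d(\alpha)<c_0n$ is not settled here, and the criterion can fail there. For example, take in $\Or_5$ three unipotent classes of type $(2,2,1)$ and one of type $(5)$. Then $d(\alpha)=0$, and $\alpha\in\Sigma_\q$ by Lemma \ref{lem-fund}. But the first three classes lift to transvections of $\Sp_4$, and any three transvections of $\Sp_4$ lie in a proper parabolic subgroup.
\end{Rem}

\subsection{Strategy of the proof}
We argue by induction on the rank. The convolutions of Dettweiler--Reiter \cite{DR} and Simpson \cite{Si24} preserve self-duality, and we apply them for as long as they lower the rank. We then look for a Higgs field with no invariant isotropic subspace over $\C(z)$. Such a field deforms to a solution whatever the eigenvalues are. For $\GL_n$, this use of Higgs bundles goes back to Simpson \cite{Si91,Si09}. The construction can fail in two ways.
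\begin{itemize}
\item[(1)] The convolutions may stop before the fundamental region is reached. We then add a trivial summand to a Higgs bundle of lower rank and deform the sum to a connection. Its composition factors are controlled by following the spectral curve through one more convolution, which is not self-dual.
\item[(2)] The vector may be orthogonal to the class of a symplectic hypergeometric system of rank two. Parity can then force isotropic vectors into the kernel of the Higgs field. We remove twice a vector $\rho$ from a finite root lattice and solve the smaller problem by induction. We then put $2\rho$ back by means of a stable quiver representation and its dual.
\end{itemize}

\section{The proof}

This section collects the numerical tools and states four reduction steps, from which Theorem \ref{ThmA} follows in \S\ref{ss-proof}. The steps themselves are proved in \S\ref{s-steps}.

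\subsection{The height of a datum}\label{ss-height}
Let $\alpha$ be an $\epsilon$-datum of rank $n$. Let $o_j=\sum_{\xi=\pm1,\,t}(-1)^{t-1}\alpha_{j,\xi,t}$ be the number of odd Jordan blocks with eigenvalue $\pm1$. The dimension formula for centralisers gives
\begin{equation}\label{eq-d}
d(\alpha)=\tfrac12\alpha^2+\ell(\alpha),\qquad 2\ell(\alpha)=\epsilon\Big(2n-\sum_j(n-o_j)\Big).
\end{equation}
The function $\ell$ is linear.

Let $\mu_j$ be the largest entry at $j$, and call the columns that attain it \emph{top} columns. Put $r_j=n-\mu_j$ and $\kappa=\sum_jr_j-2n$. If the columns are ordered by decreasing entries, then $\kappa\ge0$ says that $\alpha$ lies in the fundamental region.

The entries at $j$ are the column lengths of a Young diagram, with rows $\lambda_1\ge\lambda_2\ge\cdots$. Its \emph{polygon} is the convex piecewise linear function $\nu_j$ on $[0,n]$ with $\nu_j(\lambda_1+\dots+\lambda_s)=s$. Away from the corners, $L_j(x)=1/\nu_j'(x)$ is the length of the row that contains $x$. Define
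\[
h(x)=(k-2)x-\sum_j\nu_j(x),\qquad H=\max h .
\]
We call $H$ the \emph{height}. The function $h$ is concave, with $h(0)=0$, $h(n)=\kappa$ and $h(n-t)\le\kappa+2t$. Moreover $\alpha^2=2\int_0^nh$. Since $0\le n-o_j\le2r_j$, we obtain
\begin{equation}\label{eq-H}
|\ell(\alpha)|\le3n+\kappa,\qquad d(\alpha)\le(2H+3)n,\qquad \alpha^2\ge nH\ \text{ if }\kappa\ge0 .
\end{equation}

We have $h'=\sum_j(1-1/L_j)-2$. Therefore:
\begin{equation}\label{eq-sph}
\parbox{0.85\textwidth}{If $h<H$ on $[x,n]$, then at each point of this interval either at most two of the $L_j$ exceed $1$, or those that do form a triple $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.}
\end{equation}

\begin{Lem}\label{lem-fund}
A vector $\gamma$ in the fundamental region with $\q^\gamma=1$ and $\gamma^2\ge\rk\gamma$ lies in $\Sigma_\q$.
\end{Lem}
\begin{proof}
It suffices to prove the inequalities on $p$ for all decompositions into positive roots. On a star-shaped quiver, \cite[Theorem 8.1]{CB01} shows that they can fail only for $m\delta$ and $e_\infty+m\delta$. Here $\delta$ is the minimal imaginary root of an affine subquiver, and $\infty$ is attached to an extending vertex. These vectors have squares $0$ and $2m-2$, which are less than their ranks.
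\end{proof}

\subsection{From $G$-irreducible to irreducible solutions}
A solution is \emph{$G$-irreducible} if it preserves no nonzero isotropic subspace. Equivalently, it is an orthogonal sum of pairwise nonisomorphic irreducible solutions. This is an open condition. We call $\alpha$ \emph{presolvable} if there is a $G$-irreducible solution with $A_j\in\overline C_j$.

\begin{Lem}\label{lem-pre}
A presolvable datum is a sum of solvable data $\gamma_i$ with $\gamma_i\cdot\gamma_l=0$ for $i\ne l$. A presolvable datum in $\Sigma_\q$ is solvable.
\end{Lem}
\begin{proof}
A $G$-irreducible solution has finite centraliser. Hence $(g_j)\mapsto\prod g_jA_jg_j^{-1}$ is a submersion at the identity. It follows that any $A_j'\in C_j$ close to the $A_j$ have nearby conjugates with product $1$. So there are $G$-irreducible solutions in the classes $C_j$ themselves.

Choose one, $\bigoplus V_i$, with the fewest summands, and let $\gamma_i$ be the vector of $V_i$. For $i\neq l$ we have $\gamma_i\cdot\gamma_l\ge0$, since this is the dimension of an $\Ext^1$ group \cite[Theorem 1.6]{CBS}. Near $V_i\oplus V_l$, the solutions with vector $\gamma_i+\gamma_l$ form a smooth stack of dimension $d(\gamma_i)+d(\gamma_l)+\gamma_i\cdot\gamma_l$. The nearby reducible ones are sums of deformations of $V_i$ and $V_l$, which have the same vectors because ranks are additive and semicontinuous. They form a locus of dimension $d(\gamma_i)+d(\gamma_l)$. Minimality therefore forces $\gamma_i\cdot\gamma_l=0$.

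If there are at least two summands, then $p(\alpha)<\sum p(\gamma_i)$, and so $\alpha\notin\Sigma_\q$.
\end{proof}

\subsection{Bounded rank}
\begin{Lem}\label{lem-small}
For each $n$, all $\epsilon$-data of rank $n$ with $d(\alpha)$ large enough are solvable.
\end{Lem}
\begin{proof}
If $d(\alpha)$ is large, many of the classes have positive dimension. Let $C$ be such a class. The sets $C'C'^{-1}$, for the components $C'$ of $C$, generate a nontrivial connected normal subgroup of $G$, which must be $G^\circ$. So if $X\subset G$ is closed and irreducible with $\dim X<\dim G$, then $\dim XC'>\dim X$ for some $C'$. Consequently any product of $2\dim G$ such classes is a whole component of $G$.

Also, $C$ generates the full matrix algebra. Hence any $n^2$ such classes contain elements that together act irreducibly. Choose these first, and use $2\dim G$ further classes to make the product equal to $1$. The order of the classes is immaterial, by the action of the braid group.
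\end{proof}

\subsection{Statement of the reduction steps}
\begin{Defn}
A \emph{symplectic pair} at $j$ is a pair of top columns of the form $(\xi,1),(\xi^{-1},1)$ with $\xi\ne\pm1$, or of the form $(\xi,1),(\xi,2)$ with $\xi=\pm1$. A \emph{boundary datum} is an orthogonal datum with $\kappa=0$ that has symplectic pairs at three punctures.

An orthogonal datum with $c=-\kappa>0$ is \emph{overlapping} if, after renumbering the punctures:
\begin{itemize}
\item at $j=1$ there is a top column $(\xi,1)$ with $\xi\ne\pm1$, and we have $\alpha_{1,1,1}\le\mu_1-c$ and $\alpha_{1,-1,1}<\mu_1$;
\item at each $j>1$ the column $(1,1)$ is top, and all other entries are at most $\mu_j-c$, with strict inequality for the eigenvalues $\pm1$.
\end{itemize}
\end{Defn}
The second notion is adapted from \cite{Si24}; see also \cite[\S2]{Len}. In the following, $n_0$ and $H_0\ge2n_0$ are large absolute constants.

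\begin{Prop}\label{p-conv}
Let $\alpha\in\Sigma_\q$ be an $\epsilon$-datum with $n\ge3$ and $\kappa<0$. There is an orthogonal or symplectic datum $\alpha_1\in\Sigma_\q$, with the same square and the same $d$, which is solvable if and only if $\alpha$ is. Either $\rk\alpha_1<n$, or $\alpha_1$ is overlapping and $\rk\alpha_1+\kappa(\alpha_1)\le n$.
\end{Prop}

\begin{Prop}\label{p-int}
An $\epsilon$-datum with $\kappa\ge0$, $n\ge n_0$ and $H\ge H_0$ is presolvable if it is not a boundary datum.
\end{Prop}

\begin{Prop}\label{p-over}
An overlapping datum with $\alpha^2\ge2H_0(n-c)$ is presolvable.
\end{Prop}

\begin{Prop}\label{p-bdry}
Let $c_0$ be large enough, and let $\alpha$ be a boundary datum with $d(\alpha)\ge c_0n$. There is an orthogonal datum $\gamma\in\Sigma_\q$ with $\rk\gamma<n$ and $d(\gamma)\ge c_0\rk\gamma$, such that $\alpha$ is presolvable if $\gamma$ is solvable.
\end{Prop}

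\subsection{The proof of Theorem \ref{ThmA}}\label{ss-proof}
Necessity is Theorem \ref{thm-GL}. For sufficiency, take $c_0\ge2H_0+3$ so large that Proposition \ref{p-bdry} holds and Lemma \ref{lem-small} covers all ranks $n<n_0$. We use induction on $n\ge n_0$. By Lemma \ref{lem-pre}, it is enough to prove presolvability.

Suppose that $\kappa<0$, and take $\alpha_1$ from Proposition \ref{p-conv}. If it has smaller rank, it is solvable by induction. Otherwise Proposition \ref{p-over} applies to it, because $\alpha^2\ge2d(\alpha)-6n\ge2H_0n$.

Suppose that $\kappa\ge0$. Then $H\ge H_0$ by \eqref{eq-H}. If $\alpha$ is not a boundary datum, Proposition \ref{p-int} applies. If it is, we apply Proposition \ref{p-bdry} and the induction hypothesis.\qed

\section{The reduction steps}\label{s-steps}

\subsection{Self-dual convolution}
We prove Proposition \ref{p-conv}. The argument follows the one given by Simpson \cite{Si24} for three punctures. We freely multiply the $A_j$ by signs whose product is $1$. We use Scott's inequality \cite{Sc}: a solution on a space $W$ with no invariants and no coinvariants satisfies $\sum\rk(A_j-1)\ge2\dim W$.

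Put the first two punctures at $0$ and $\infty$, and let $u=\sum_{j>2}\rk(A_j-1)$. For $s\in\C^*$, let $w_s\in\mathbb Z^u$ list the sizes of the Jordan blocks of $A_1$ at $s$, the negatives of the sizes of those of $A_2$ at $s^{-1}$, and zeros. Scott's inequality ensures that there are at most $u$ such blocks.

Let $f$ be a rational function of degree $1$ or $2$ whose divisor lies in $\C^*$ and is stable under inversion. Put $\sigma=f(0)/f(\infty)=\pm1$. The zeros and poles of $f$ are the local eigenvalues of an irreducible hypergeometric system $\mathcal H_f$. It is symplectic if $\sigma=1$ and orthogonal if $\sigma=-1$ \cite{BH}. Multiplicative middle convolution with $\mathcal H_f$ is a composite of $\deg f$ of Katz's convolutions and rank one twists, and convolution with $\mathcal H_{1/f}$ is its inverse. It preserves irreducibility and $\alpha^2$, and it acts on local monodromy as follows (see \cite{Ka96,Ka12} and \cite[\S2]{BR}):
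\begin{itemize}
\item it adds $\ord_sf$ to every entry of $w_s$;
\item for $j>2$, it multiplies the restriction of $A_j$ to $\im(A_j-1)$ by $\sigma$.
\end{itemize}
The new rank is positive because $n\ge3$. A generic fibre of the transform of $V$ is the middle $H^1$ of the tensor product of $V$ with a pullback of $\mathcal H_f$. By Poincar\'e duality, an invariant form of sign $\epsilon$ thus becomes one of sign $\sigma\epsilon$.

We check that an $\epsilon$-datum becomes a $\sigma\epsilon$-datum with the same $d$. Both numbers $\ord_{\pm1}f$ are even if $\sigma=1$, and both are odd if $\sigma=-1$. At the first two punctures, the parity condition says that each integer $t$ with $(-1)^t=\epsilon$ occurs an even number of times in $w_{\pm1}$. For $t=0$ this follows from $\q^\alpha=1$. At $j>2$, passing to $\im(A_j-1)$ shortens exactly the blocks with eigenvalue $1$. So in both cases the parity condition for $\epsilon$ turns into that for $\sigma\epsilon$. (The condition on trivial blocks of size one at $j>2$ follows from the parity of the new rank.) If $\sigma=1$, then $o_1+o_2$ and the $n-o_j$ for $j>2$ do not change. If $\sigma=-1$, they become $2u-o_1-o_2$ and $2\rk(A_j-1)-(n-o_j)$. By \eqref{eq-d}, $\ell$ is preserved.

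Now suppose that none of these operations lowers the rank. Let $\beta$ have rank one and be supported on columns $(\xi_j,1)$. We claim that
\begin{equation}\label{eq-one}
\alpha\cdot\beta<0\quad\Longrightarrow\quad\text{exactly one }\xi_j\text{ differs from }\pm1 .
\end{equation}
Let $m$ be the number of $\xi_j\neq\pm1$. By Scott's inequality, $\alpha\cdot\beta<0$ implies $\q^\beta\ne1$.
\begin{itemize}
\item If $m=0$, normalise the eigenvalues to $(-1,1,\dots,1)$. Then $f=(s-1)/(s+1)$ changes the rank by $\alpha\cdot\beta$.
\item If $m=2$, normalise them to $(\xi,\eta,1,\dots,1)$. Scott's inequality gives $\xi\ne\eta^{\pm1}$. The function with poles $\xi^{\pm1}$ and zeros $\eta^{\pm1}$ changes the rank by $2\alpha\cdot\beta$.
\item If $m=3$, there is an $\SL_2$-local system $W$ with eigenvalues $\xi_j^{\pm1}$ that is scalar at the remaining punctures. For an irreducible $\GL_n$-solution $V$, Scott's inequality for $\Hom(W,V)$ reads $\alpha\cdot\beta\ge0$.
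\item If $m\ge4$, then $\alpha\cdot\beta\ge0$, since an eigenvalue $\xi\ne\pm1$ has multiplicity at most $n/2$.
\end{itemize}
This proves \eqref{eq-one}.

Apply \eqref{eq-one} to all choices of top columns. After renumbering and changing signs, the top columns at $j=1$ have eigenvalues different from $\pm1$, and $(1,1)$ is top at every $j>1$. Let $(\xi,1)$ be top at $j=1$, and put $c=-\kappa$. By \eqref{eq-one} again, $\alpha_{1,\pm1,1}\le\mu_1-c$, and $\alpha_{j,\eta,1}\le\mu_j-c$ for $j>1$ and $\eta\ne\pm1$. The functions with poles $\xi^{\pm1}$ and zeros $\{1,1\}$ or $\{1,-1\}$ change the rank by $\mu_2-2c-\alpha_{2,1,2}$ and $\mu_2-2c-\alpha_{2,-1,1}$ respectively. So these numbers are nonnegative, and the same holds at every $j>1$. If $\epsilon=1$, the datum is therefore overlapping.

If $\epsilon=-1$, convolve using $f=(s-1)/(s+1)$ and change the signs of $A_1$ and $A_2$. The result is orthogonal. The numbers $n$, $c$ and $\mu_j$ for $j>1$ all increase by $\mu_1-c-\alpha_{1,-1,1}\geq0$, and $\alpha_{1,-1,1}$ becomes $\mu_1-c$. The other entries are only relabelled, and those belonging to the eigenvalues $\pm1$ still do. The bound on $\alpha_{1,1,1}$ is Scott's inequality. So the new datum is overlapping, with the same $n-c$.\qed

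\subsection{Higgs bundles and connections}\label{ss-Higgs}
Let $z_1,\dots,z_k\in\C$ be the punctures. Fix a set $\Xi$ of representatives of the pairs $\{\xi,\xi^{-1}\}$ with $\xi\ne\pm1$, and choose a sign $s_j$ for each $j$.

A \emph{Higgs bundle of type $\alpha$} is a vector bundle $E$ on $\mathbb P^1$, with an $\epsilon$-symmetric form that is perfect away from the punctures, a skew logarithmic Higgs field $\phi\,dz/\prod(z-z_j)$, and the following structure at each $z_j$, where we take $z_j=0$.
\begin{itemize}
\item The lattice $L=E\otimes\C[[z]]$ and its dual satisfy $zL^\vee\subset L\subset L^\vee$. This gives two $\epsilon$-symmetric spaces $V_+=L/zL^\vee$ and $V_-=L^\vee/L$.
\item The space $V_{s_j}$ carries an isotropic flag whose graded pieces have dimensions $\alpha_{j,\xi,t}$, $\xi\in\Xi$, in some order. Let $U_j$ be its largest member.
\item The residue preserves the flag and vanishes on its graded pieces. On $U_j^\perp/U_j$ and on $V_{-s_j}$, it lies in the closures of the nilpotent orbits given by the Jordan types of $C_j$ at $s_j$ and $-s_j$.
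\end{itemize}
We call it \emph{anisotropic} if $\phi$ preserves no nonzero isotropic subspace of the generic fibre. In that case it has no infinitesimal automorphism. Indeed, such an endomorphism has constant eigenvalues, so an eigenspace or the image of its last nonzero power would be invariant and isotropic.

Let $K$ be the algebraic closure of $\C((\hbar))$.

\begin{Lem}\label{lem-def}
A Higgs bundle of type $\alpha$ with no infinitesimal automorphism deforms, compatibly with its form and flags, to an $\hbar$-connection $\hbar\nabla$ over $\C[[\hbar]]$. For a suitable field isomorphism $K\cong\C$, the local monodromies of $\nabla$ lie in the $\overline C_j$. If the Higgs bundle is anisotropic, then $\nabla$ is $G$-irreducible.
\end{Lem}
\begin{proof}
Let $\mathfrak p$ be the sheaf of skew endomorphisms that preserve the lattices and flags. Let $\mathfrak p^+$ be the subsheaf acting trivially on all the graded pieces. Prescribe any deformation of $\hbar$ and of the graded residues. The obstructions to lifting it lie in $\mathbb H^2(\mathfrak p^+\to\mathfrak p^+\otimes\Omega(\log))$. By Serre duality this space is dual to $\mathbb H^0(\mathfrak p\to\mathfrak p\otimes\Omega(\log))=0$. Thus the moduli stack is smooth over the space of $\hbar$ and graded residues.

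A compatible connection induces a skew endomorphism of $V_+$, and a skew endomorphism minus $\frac12$ of $V_-$. We prescribe the graded residues of $\hbar\nabla$ as follows. The nilpotent parts are kept constant. On the pieces belonging to $\xi$, the residue of $\nabla$ is a scalar $\zeta$ with $e^{-2\pi i\zeta}=\xi$, which depends only on $\xi$ and $s_j$. Choose an isomorphism $K\cong\C$ that fixes these numbers and the $z_j$. No two exponents differ by a nonzero integer, so the monodromy is conjugate to the exponential of the residue. It therefore lies in $\overline C_j$.

Finally, a $\nabla$-stable isotropic subspace over $K(z)$ reduces, with respect to the Gauss valuation, to a $\phi$-stable isotropic subspace over $\C(z)$.
\end{proof}

We will produce the flags by induction of nilpotent orbits \cite[\S\S6.3, 7.3]{CM}. They exist as soon as the residue on $V_{s_j}$ lies in the closure of the induced orbit. The partition of this orbit is obtained by adding all columns with eigenvalue different from $\pm1$ to the Jordan type at $s_j$, and then \emph{collapsing}. To collapse a partition, list in decreasing order its positive parts $t$ with $(-1)^t=\epsilon$. Append a $0$ if their number is odd, which can happen only for $\epsilon=1$. Group them in consecutive pairs, and replace each unequal pair $(t,t')$ by $(t-1,t'+1)$. This lowers each partial sum by at most $1$.

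\subsection{Local Higgs fields}\label{ss-local}
Let $P=y^n+\sum_{i\text{ even}}a_iy^{n-i}$ have coefficients in a field $F\supset\C$. In the orthogonal case fix $u\in F^*$, and if $n$ is even suppose that $a_n=uv^2$ with $v\in F$ given. Kostant's section provides an $\epsilon$-symmetric space $V(P)$ with a skew operator $\phi$ whose characteristic polynomial is $P$. We describe it, omitting nonzero constant factors.

For $\Sp_n$, and for $\Or_n$ with $n$ odd, the basis is $e_x$ for $x=-\frac{n-1}2,\dots,\frac{n-1}2$. The form pairs $e_x$ with $e_{-x}$, and $\phi$ is the shift $e_x\mapsto e_{x+1}$ plus \emph{back arrows}. The arrows with coefficient $a_{2l}$ are
\[
e_{l-1/2}\mapsto e_{-l+1/2}\quad(\epsilon=-1),\qquad e_l\mapsto e_{1-l}\ \text{ and }\ e_{l-1}\mapsto e_{-l}\quad(\epsilon=1).
\]
For $\Or_n$ with $n$ even, take this space for $(P-a_n)/y$. Add an orthogonal vector $e'$ of norm $u$, and the arrows $e_{\max}\mapsto ve'$ and $e'\mapsto uve_{\min}$. For $\Or_n$ with $n$ odd, multiply the form by $u$. In both cases the discriminant is $u$.

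Let $F$ be the field of Laurent series over an algebraically closed field. Norm maps over $F$ are surjective, and quadratic forms are classified by rank and discriminant. Therefore:
\begin{equation}\label{eq-unique}
\parbox{0.85\textwidth}{An $\epsilon$-symmetric space over $F$ with a semisimple skew operator, whose nonzero eigenvalues are simple, is determined by its characteristic polynomial and its discriminant.}
\end{equation}

Let $\lambda^+$ and $\lambda^-$ be partitions of total size $n$ that satisfy the parity condition. Their \emph{rows} are $\lambda_s=\lambda_s^++\lambda^-_s$, and $\nu$ denotes the polygon of these rows. For each sign, match the parts $t$ with $(-1)^t=\epsilon$ in consecutive equal pairs, including the zero parts if $\epsilon=1$. Each such pair \emph{links} two rows. The nonzero connected components are of two kinds:
\begin{itemize}
\item a \emph{double}, which consists of two rows linked twice;
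\item a \emph{chain}, with rows $b_0+b_1,\,b_1+b_2,\dots,b_{m-1}+b_m$. The parts $b_g$ alternate between $\lambda^+$ and $\lambda^-$, and only $b_0$ and $b_m$ are unmatched.
\end{itemize}
If $n$ is odd, the last chain continues indefinitely with zero parts. All other components have even size. An edge of $\nu$ that contains a double consists entirely of doubles. We call it a \emph{square edge}. Its rows have even length.

Suppose that $a_i,u,v\in\C[z]$. For an edge of $\nu$ that starts at $(i_0,s_0)$ and has slope $1/t$, the \emph{edge polynomial} is $\sum_lc_lX^l$, where $c_l$ is the coefficient of $z^{s_0+l}$ in $a_{i_0+lt}$ and $a_0=1$. We call $P$ \emph{admissible} if $\val a_i\ge\nu(i)$ for all $i$, and the polynomial of each square edge is a square. If $\epsilon=1$, we also require $\val u\equiv|\lambda^-|\pmod2$. For a single partition, conditions of this kind appear in \cite{Sp,BK,BDDP}.

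\begin{Lem}\label{lem-local}
If $P$ is admissible, then $V(P)\otimes\C((z))$ has a $\phi$-stable lattice $L$ with $zL^\vee\subset L\subset L^\vee$, such that the operators induced on $V_\pm$ lie in the closures of the nilpotent orbits of types $\lambda^\pm$.
\end{Lem}
\begin{proof}
\emph{Reduction to a generic polynomial.} Bound the degrees of the coefficients by a large integer. Choose square roots of the polynomials of the square edges. By changing signs, starting from the last edge, we can make them agree at common vertices, and agree with the leading coefficient of $v$ at the vertex $n$. Thus $P$ belongs to a family of admissible polynomials parametrised by an affine space, whose coordinates are the coefficients of these square roots and all the remaining allowed coefficients. The form on $V(P)$ is constant in this family. Lattices form an ind-projective variety, and the conditions imposed on them are closed. So it suffices to treat the geometric generic point of the family.

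At that point $P$ is squarefree, and its Newton polygon touches $\nu$ at the ends of all the finite components. If such a point is interior to an edge of the Newton polygon, then that edge lies on $\nu$, by convexity. The polynomial of that edge has simple roots, or exactly double roots if it is a square edge. By Hensel's lemma, $P$ factors into polynomials $P_B$, one for each component $B$, whose Newton polygons lie above those of the components. Each $P_B$ is even, except for one odd factor if $n$ is odd. By \eqref{eq-unique}, we may treat the components separately and take the orthogonal sum.

\emph{Doubles.} Let the edge have slope $1/t$ and end at $(i_1,s_1)$. Substitute $z=Xy^t$ in $P$ and divide by the largest possible power of $y$. We obtain a function of $X$ and $y^2$ with a double root $X_0\ne0$ at $y=0$. Its derivative with respect to $y^2$ is nonzero there, since it involves the free coefficient of $z^{s_1}$ in $a_{i_1-2}$. So there are two branches, exchanged by $y\mapsto-y$. Hence $P_B=f(y)f(-y)$ with $f$ Eisenstein of degree $t$.

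Take $W\oplus W^*$ with $W=F[y]/(f)$. Let $M\subset W$ be the ring of integers, and let $t=t^++t^-$ be the splitting of the row. The lattices $M\supset y^{t^+}M\supset zM$ and their duals give residues of types $(t^+,t^+)$ and $(t^-,t^-)$.

\emph{Chains.} Take $V(P_B)$, with $u=z^m$ for a finite orthogonal chain and $u=1$ for the infinite one. Divide the basis into consecutive blocks, symmetrically about the centre. The central block has size $b_0$, and the blocks numbered $\pm g$ have size $b_g$. In a finite chain, the two outermost blocks, together with $e'$ if it is present, have total size $b_m$. Give the vectors in block $\pm g$ the valuation $\pm g/2$, and give $e'$ the valuation $m/2$. Let $L$ be the lattice of vectors of nonnegative valuation. The shift preserves $L$ and induces exactly the required Jordan blocks.

Consider a back arrow with coefficient $a_i$, and let $g$ be the larger of the absolute values of the numbers of the two blocks that it joins. Then $i>b_0+2(b_1+\dots+b_{g-1})$ if $g\geq1$, so $\val a_i\ge\max(g,1)$. Hence the arrow preserves $L$. It contributes to the residue only if it joins the blocks $g$ and $-g$ and
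\[
i\le b_0+2(b_1+\dots+b_{g-1})+b_g .
\]
For a matched part $b_g$, this inequality says that a path which runs through the two blocks by way of this arrow has at most $b_g$ vertices. So the $b_g$-th power of the residue vanishes on them, and its type is at most $(b_g,b_g)$. On the outermost piece, of dimension $b_m$, the residue is nilpotent, so its type is at most $(b_m)$. Finally, multiplying the form by $z$ exchanges $V_+$ and $V_-$, so we can give $b_0$ the correct sign.
\end{proof}

\subsection{Anisotropic Higgs bundles}
By Lemma \ref{lem-def}, the next statement implies Proposition \ref{p-int}.

\begin{Prop}\label{p-aniso}
Let $\alpha$ be an $\epsilon$-datum with $\kappa\ge0$, $n\ge n_0$ and $H\ge H_0$ that is not a boundary datum. There is an anisotropic Higgs bundle of type $\alpha$ with characteristic polynomial $y^rP'$, where $r\le2$ and $P'$ is irreducible over $\C(z)$.

Suppose moreover that $\epsilon=1$, that $\kappa=0$, and that $(1,1)$ is top at every puncture. Then we can take all $s_j=1$ and $r\le1$, and arrange that $\phi$ kills no nonzero global section.
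\end{Prop}
\begin{proof}
If $1$ or $-1$ has a top column at $j$, take $s_j$ to be such an eigenvalue. Otherwise choose $s_j$, if possible, so that its multiplicity is congruent to $\mu_j$ modulo $2$. Let $\lambda_j^\pm$ be the collapsed partitions of \S\ref{ss-Higgs}, let $\tilde\nu_j$ be their polygon, and let $m_j$ be the number of rows. Then $\tilde\nu_j\le\nu_j+1$.

We have $m_j=\mu_j$, except possibly when $\epsilon=1$, $n$ is even and no top column has eigenvalue $\pm1$. If $m_j\neq\mu_j$ we call $j$ \emph{defective}. In that case $m_j=\mu_j+1$, and the last row of the diagram of $C_j$, of even length $t$, is replaced by two rows $t-1$ and $1$.

In the orthogonal case, let $u$ be the product of the $z-z_j$ with $\det C_j=-1$. It has even degree. We look for
\[
P=y^n+b\,y^{n-i}+a\,y^{n-e},\qquad\deg b\le i(k-2),\quad\deg a\le e(k-2),\quad a\ne0 .
\]

\emph{The coefficient $a$.} Put $d_e=e(k-2)-\sum_j\lceil\tilde\nu_j(e)\rceil$. This is the number of zeros of $a$ that we may choose freely. At most $4+2\kappa/n$ punctures have more than one top column, since these have $r_j\ge n/2$. If $\kappa\le3$, then \eqref{eq-sph} holds on $[n-2,n]$.

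(i) \emph{$n$ is even and $d_n\ge0$.} This includes all symplectic data. Take $e=n$. If $\epsilon=1$, then $m_j\equiv\val_{z_j}u\pmod 2$, so we can take $a=uv^2$.

(ii) \emph{$n$ is odd.} Take $e=n-1$. Then $d_e=\kappa+2-B$, where $B$ is the number of punctures with more than one top column. By the above, $d_e<0$ forces $\kappa=0$ and $B=3$. For $n$ odd, the numbers of Jordan blocks at $1$ and at $-1$ have opposite parities. So each of these three punctures has a symplectic pair, which is excluded. Hence $d_e\ge0$.

(iii) \emph{$n$ is even and $d_n<0$.} Here $\epsilon=1$, and $d_n$ is even and equals $\kappa$ minus the number of defective punctures. Hence $\kappa\le3$, and by \eqref{eq-sph} at most three punctures are defective. So $d_n=-2$. Either $\kappa=1$ with three defective punctures, or $\kappa=0$ with two. Take $e=n-2$ and $v=0$. Then
\[
d_e=2-\sum_j\tau_j,\qquad\text{where }\tau_j=2-m_j+\lceil\tilde\nu_j(n-2)\rceil .
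\]
A defective puncture has a symplectic pair. By \eqref{eq-sph}, and since $\alpha$ is not a boundary datum, no other puncture has one. So at every puncture the last collapsed row has length $1$, or consists of two unmatched parts equal to $1$. Hence $\tau_j\le1$.

Moreover, $\tau_j=0$ if $L_j=1$ on $[n-2,n]$, and also if $j$ is defective with $t=2$. If three punctures have $L_j>1$ somewhere on $[n-2,n]$, then \eqref{eq-sph} shows that some defective puncture has $t=2$. Hence $d_e\ge0$.

In cases (ii) and (iii), we can choose $a$ so that $ua$ is not a square. If $d_e>0$, we give $a$ a simple zero away from the punctures. If $d_e=0$, then $ua$ has odd valuation at any puncture counted by $B$ in case (ii), and at any puncture with $\tau_j=1$ in case (iii).

In all three cases, a square edge that contains $e$ ends at $e$. In (ii) and (iii) this is because the last row does not belong to a double.

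\emph{The coefficient $b$.} Let $i$ be the even number among $e/2$ and $e/2+1$. Call $j$ \emph{large} if $r_j\ge n/10$. At the other punctures, $i$ lies inside an edge of slope $1$, and we require $\val b\ge\tilde\nu_j(i)=\nu_j(i)$. At a large puncture we require $\val b>\tilde\nu_j(i)$, with one exception. If a single square edge joins $0$ to $e$, then $i=e/2$, and we prescribe the coefficient of $b$ on that edge so as to complete the square. The polynomial of any other square edge is then a constant or a monomial of even degree. So $P$ is admissible at every puncture.

Let $B'$ be the number of large punctures. The allowed $b$ form an affine space under $H^0(\mathcal O(m))$ with $m\ge h(i)-2B'$, provided that $m\ge-1$. By concavity, each large puncture contributes at least $n/30$ to $\sum_j(i-\nu_j(i))=h(i)+2i$. So $B'\le60+30h(i)/n$. Also $h(i)\ge H/3$. Hence $m\ge1$ if $n_0$ and $H_0$ are large.

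The polynomials $P'=y^e+by^{e-i}+a$ therefore span a linear system that contains $c(z)y^{e-i}$ and $zc(z)y^{e-i}$ for some $c\ne0$. The associated rational map has two-dimensional image. By Bertini's theorem, and since $P'$ is monic and $a\neq0$, the general $P'$ is irreducible.

\emph{The bundle.} Take $V(P)$ over $\C(z)$. Its standard basis gives a self-dual $\phi$-stable lattice at all finite points other than the punctures. At $\infty$, the degree bounds and \eqref{eq-unique} give a self-dual lattice stable under $z^{2-k}\phi$. At the punctures we use Lemma \ref{lem-local} and then choose flags. This gives a Higgs bundle of type $\alpha$.

Its generic fibre is the orthogonal sum of an irreducible $\phi$-module and $\ker\phi$. The kernel has rank $n-e\le2$. When it is nonzero, its discriminant is $ua$, which is not a square. So the Higgs bundle is anisotropic. If the kernel has rank one, a nonzero global section of it would have nonzero constant norm, which is impossible. Under the additional hypotheses no puncture is defective, so case (iii) does not occur.
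\end{proof}

\subsection{Overlapping data}
We prove Proposition \ref{p-over}. Let $\xi\in\Xi$ have a top column at $j=1$, and take all $s_j=1$.

\emph{A smaller datum.} We define a datum $\alpha'$ of rank $n'=n-c$; this numerical operation appears in \cite{Si24}. At each $j>1$, remove $c$ trivial Jordan blocks. At $j=1$, remove the first columns of $\xi$ and $\xi^{-1}$, and insert two columns of lengths $\mu_1$ and $\mu_1-c$ in front of those of the eigenvalue $1$.

This is an orthogonal datum, because $\q^\alpha=1$ gives $\mu_1-c=\sum_{j>1}r_j-n\equiv\alpha_{1,1,1}\pmod 2$. We have $\kappa(\alpha')=0$ and $\alpha'^2=\alpha^2$. Hence its height is at least $H_0$, and $n'\ge H_0/2\ge n_0$. At every puncture the column $(1,1)$ is top, and the number of top columns is odd. By \eqref{eq-sph}, $\alpha'$ is not a boundary datum.

Let $E'$ be given by the second part of Proposition \ref{p-aniso}, so that $\deg P'\ge n'-1$. Let $Y$ be its residue on $U_1^\perp/U_1$. The properties of $E'$ are open, so by the smoothness in Lemma \ref{lem-def} we may assume that $Y$ has exactly the Jordan type prescribed by $\alpha'$.

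\emph{A Higgs bundle of type $\alpha$.} Let $E=E'\oplus\mathcal O^c$, with zero Higgs field on $\mathcal O^c$. The space $\ker Y$ has dimension $\mu_1$, and the form on it has rank $c$. Choose a surjection $\ker Y\to\C^c$ that changes the sign of the form. Its graph is isotropic, and we use it to add one step to the flag at $z_1$. On the new space $U_1^\perp/U_1$, the residue has the partition of $Y$ with its first two columns removed. So $E$ has type $\alpha$. By construction,
\begin{equation}\label{eq-transv}
\C^c\cap U_j=0\ \text{ for all }j,\qquad \C^c\cap U_1^\perp=0 .
\end{equation}

An infinitesimal automorphism of $E$ maps $\mathcal O^c$ to itself, because $\phi$ kills no section of $E'$. Being skew, it also preserves $E'$, where it vanishes. Since it preserves the graph, it vanishes on $\mathcal O^c$ as well. So Lemma \ref{lem-def} gives a connection $V$ over $K\cong\C$, and it remains to show that $V$ is $G$-irreducible.

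\emph{Its composition factors.} For a composition factor $W$ of $V$, put
\[
N(W)=\sum_{j>1}\rk(A_j-1)|_W-\dim\ker(A_1-\xi)|_W .
\]
Move $z_1$ to $\infty$. Then $N(W)$ is the rank of a middle convolution of $W$. It vanishes only if $W$ is trivial, or has rank one and just two singularities, one of them at $z_1$ with eigenvalue $\xi$ \cite{Ka96}. Since the monodromies of $V$ lie in the $\overline C_j$, we have
\begin{equation}\label{eq-N}
\sum_WN(W)\le\sum_{j>1}r_j-\mu_1=n' .
\end{equation}
Each $W$ reduces to a Higgs field with respect to the Gauss valuation. For exactly one factor $W_0$, the characteristic polynomial of this field is divisible by $P'$. We claim that $N(W_0)\ge\deg P'$.

Let $R$ be the valuation ring, with uniformiser $\pi$, of a finite extension of $\C((\hbar))$ over which $W_0$ is defined. Let $\mathcal A=R\langle z,y\rangle$ with $y=\hbar\partial_z$. For a holonomic $\mathcal A[1/\pi]$-module $M$, choose a finitely generated $\mathcal A$-lattice $M_0$. The support $\operatorname{SS}(M)\subset\mathbb A^2$ of $M_0/\pi M_0$ does not depend on the lattice. Localising at the Gauss valuation shows two things. First, the generic rank of $M$ is at least the degree over the $z$-line of any curve in $\operatorname{SS}(M)$. Second, if $M$ is the middle extension of $W_0$, then $\operatorname{SS}(M)$ contains the spectral curve defined by $P'$.

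Middle convolution is the composite of the Fourier transform, a twist by a power $y^\zeta$ followed by middle extension across $y=0$, and the inverse Fourier transform \cite{Ka96,Ar}. After inverting $y$, it is the pullback by an automorphism $z\mapsto z+\hbar\zeta y^{-1}$, which is the identity modulo $\pi$. So it does not change $\operatorname{SS}(M)$ away from $y=0$. This proves the claim.

Now suppose that $W\subset V$ is irreducible and isotropic. Then $W\oplus W^*$ occurs in the semisimplification of $V$, and neither summand is $W_0$. By \eqref{eq-N}, $N(W)+N(W^*)\le1$. So $W$ is trivial, or it has rank one and just two nontrivial eigenvalues, $\xi$ and $\xi^{-1}$.

The exponents of $W$ sum to zero, so it is spanned by a global section. Scale this section to have a nonzero reduction modulo $\pi$. The reduction is killed by $\phi$, so it is a nonzero vector of $\C^c$. If $W$ is trivial, this vector lies in $U_1^\perp$. Otherwise it lies in $U_j$ at the puncture where $W$ has eigenvalue $\xi$. Both cases contradict \eqref{eq-transv}.\qed

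\subsection{A doubling lemma}
Let $\Delta$ be the root system of a Dynkin subquiver, for some ordering of the columns, and suppose that $D\Delta=\Delta$. Let $\Delta_\q=\{\beta\in\Delta:\q^\beta=1\}$, and let $\mathcal S$ be its set of simple roots. The involution $D$ preserves the positive roots of $\Delta_\q$, so it permutes $\mathcal S$.

\begin{Lem}\label{lem-double}
Let $\rho=D\rho$ be a sum of elements of $\mathcal S$, with $\rho\cdot\beta\le0$ for all $\beta\in\mathcal S$. Let $\gamma$ be a solvable datum with $\gamma^2>0$. If $\alpha=\gamma+2\rho$ is an $\epsilon$-datum and $\alpha\cdot\beta\ge0$ for all $\beta\in\mathcal S$, then $\alpha$ is presolvable.
\end{Lem}
\begin{proof}
We use a form of the category of multiplicative preprojective modules in which duality is visible, modelled on \cite{KP}. An object is a solution $(A_j)$ on a space $V$, together with finite chains
\[
V_{j,\xi,0}\rightleftarrows V_{j,\xi,1}\rightleftarrows\cdots
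\]
with maps $a$ to the right and $b$ to the left. Here $V_{j,\xi,0}$ is the generalised $\xi$-eigenspace of $A_j$. We require $ba=\log(A_j/\xi)$ on $V_{j,\xi,0}$, and $ab=ba$ on the other spaces. The vector of the object has entries $\dim V_{j,\xi,t-1}-\dim V_{j,\xi,t}$. Splitting each leg by eigenvalues identifies this category with that of \cite{CBS}.

By \cite[Theorems 1.6 and 1.9]{CBS}, each $\beta\in\mathcal S$ is the vector of a unique simple object $S_\beta$, which has no self-extensions. For two nonisomorphic simple objects, $\dim\Ext^1$ is the product of their vectors.

Duality acts by $(A_j,a,b)\mapsto({}^tA_j^{-1},{}^tb,-{}^ta)$. A self-dual object carries forms of sign $(-1)^t\epsilon$ on the spaces $\bigoplus_\xi V_{j,\xi,t}$. If it has vector $\alpha$, then $A_j\in\overline C_j$. An invariant isotropic subspace of $V$ generates an isotropic subobject. So, by the Hilbert--Mumford criterion, it suffices to find a self-dual object with vector $\alpha$ that is \emph{stable}, meaning that it has closed orbit and finite stabiliser.

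The maps $a,b$ form linear Hamiltonian spaces. Exponentiating them near the nilpotent locus, inducing from the centralisers of the semisimple parts, and fusing, we present the objects as the identity fibre of a group-valued moment map \cite{AMM}. The self-dual objects are described in the same way, by passing to the fixed points of duality. Consider a semisimple self-dual object $M$, with stabiliser $Z$, and let $T$ be the part of $\Ext^1(M,M)$ fixed by duality. The Luna slice at $M$ is cut out in $T$ by equations whose quadratic part is the moment map $T\to\operatorname{Lie}(Z)^*$; see \cite{AMM,Lo}. At a stable zero of the moment map, this map is a submersion. Such a zero is therefore tangent to an arc of stable points of the slice. So it suffices to find one.

Let $V_\gamma$ be an irreducible solution for $\gamma$, regarded as a simple self-dual object. Write $\rho=\sum v_\beta\beta$, and take
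\[
R=\bigoplus_\beta S_\beta^{v_\beta},\qquad M=V_\gamma\oplus R\oplus R^* .
\]
Put $w_\beta=-\rho\cdot\beta\geq0$. The space $E_\beta=\Ext^1(S_\beta,V_\gamma)$ has dimension $\alpha\cdot\beta+2w_\beta\ge2w_\beta$. Duality pairs $E_\beta$ perfectly with $E_{D\beta}$, and the pairing is symmetric or skew if $\beta=D\beta$. So we can choose subspaces $W_\beta\oplus W'_\beta\subset E_\beta$, each summand of dimension $w_\beta$, such that $\bigoplus W_\beta$ and $\bigoplus W'_\beta$ are isotropic and dual to each other.

The self-extensions of $R$, together with its extensions with $V_\gamma$ along the $W_\beta$, form Nakajima's space of framed representations with dimension vectors $(v,w)$ for the Dynkin diagram $\mathcal S$. Since $w$ is the image of $v$ under the Cartan matrix, the associated weight is zero, and in particular dominant. By \cite[\S10]{Nak}, the moment map has a zero $x$ with closed orbit and trivial stabiliser. This means that no nonzero subrepresentation is killed by the framing, and that the framing generates the representation.

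The dual point $x^*$ has the same properties for $R^*$ and the $W'_\beta$. The two framings are independent. So $x\oplus x^*\in T$ is a zero of the moment map with these properties again, and it is stable.
\end{proof}

\subsection{Boundary data}
We prove Proposition \ref{p-bdry}. Let the symplectic pairs be at $j=1,2,3$. By \eqref{eq-H} we may assume that $H$ is large, and then $n\ge H/2$ is large too. Let $x_0$ be the largest point with $h(x_0)=175$.

By \eqref{eq-sph}, on $[x_0,n]$ we have $L_j=1$ for $j>3$, and $|h'|=\sum_{j\le3}1/L_j-1\le\frac12$. In particular, each $j>3$ has a single top column, whose eigenvalue is $\pm1$. We distinguish two cases, according to the value of $(L_1,L_2,L_3)$ just to the right of $x_0$.

\smallskip
\emph{Type $D$: the triple is $(2,2,m)$.} Here $h'=-1/L_3$, so $[x_0,n]$ contains exactly $175$ rows of the third diagram. Let $\eta$ be an eigenvalue of the symplectic pair at $j=3$. It has $\mu_3\ge3$ Jordan blocks, and their sizes are at least $2$ if $\eta=\pm1$.

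Among the three smallest of these blocks, choose two whose sizes $l_1\le l_2$ have the same parity. If $\eta=\pm1$, the parity condition allows us to take them equal, or both odd. Replace them by two blocks of size $l=(l_1+l_2)/2$, and do the same for $\eta^{-1}$. This gives an orthogonal datum $\alpha^-$ with $\kappa=0$, whose classes lie in the closures of those of $\alpha$.

Define a set of columns at $j=3$ by
\[
I=\{(\eta^{\pm1},t):t\le l\},
\]
omitting $t=1$ if $\eta=\pm1$ and $l$ is odd. It has an even number $2s>0$ of elements. Let $\rho$ be the vector of rank $2s$ with entry $1$ on $I$, entry $s$ on each top column at $j=1,2$, and entry $2s$ on the top column at $j>3$. Put $\gamma=\alpha^--2\rho$.

We remove $4s$ boxes at $j=3$. This is at most the total length of the last three rows, so $4s\le n-x_0<n$. Hence the diagrams at $j=1,2$ end with at least $2s$ rows of length $2$, and those at $j>3$ end with at least $4s$ rows of length $1$. It follows that $\gamma$ is an orthogonal datum with $\kappa(\gamma)\ge0$.

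Let $\omega=\alpha-\gamma$, which has rank $4s$. Its entries at $j=3$ lie in $\{0,1,2\}$. They are nonzero only on columns where the entry of $\alpha$ is at least $\mu_3-2$. Since $\kappa(\alpha)=0$, we get
\[
\alpha\cdot\omega\le2\rk\omega,\qquad-\omega^2\le2\rk\omega,\qquad|\ell(\omega)|\le\rk\omega .
\]
Thus $d(\alpha)-d(\gamma)\le4\rk\omega$, and so $d(\gamma)\ge c_0\rk\gamma$. By \eqref{eq-H} and Lemma \ref{lem-fund}, $\gamma\in\Sigma_\q$.

Let $\Delta$ be the root system supported on the top columns at $j\ne3$ and on the columns $(\eta^{\pm1},t)$, $t\le l$, at $j=3$. It has type $D$. The vector $\rho$ is a sum of $s$ roots of rank two in $\Delta_\q$. For $\beta\in\Delta$, the number $-\rho\cdot\beta$ is the sum of the entries of $\beta$ on $I$. This is nonnegative for $\beta\in\mathcal S$. Indeed, roots of positive rank have nonnegative entries, and $I$ is closed under increasing $t$ up to $l$. Also $\alpha^-\cdot\beta\ge0$ for $\beta\in\mathcal S$, since $\alpha^-$ is a datum with $\kappa=0$. By Lemma \ref{lem-double}, if $\gamma$ is solvable then $\alpha^-$ is presolvable, and hence so is $\alpha$.

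\smallskip
\emph{Type $E$: the triple is $(2,3,m)$ with $3\le m\le5$.} Here $\frac1{30}\le|h'|\le\frac12$ on $[x_0,n]$, so $350\le n-x_0\le5250$. The triple is monotone and takes at most five values on this interval. It is therefore constant on a subinterval of length at least $70$. Let $l_j$ be the value of $L_j$ there. Every diagram has at least $12$ rows of length exactly $l_j$.

Order the columns by decreasing entries, and let $\Delta$ be the root system supported on the first $l_j$ columns at each $j$. It is of finite type, of rank at most $8$, and stable under $D$. For simple roots $e$ we have
\[
0\le\alpha\cdot e\le5250\ \text{ if }e\in\Delta,\qquad\alpha\cdot e\ge12\ \text{ if $e\notin\Delta$ is adjacent to }\Delta .
\]
The three symplectic pairs define a $D$-invariant root of rank two in $\Delta_\q$. Let $\theta$ be the highest root of the component of $\Delta_\q$ that contains it. Then $D\theta=\theta$ and $\rk\theta\ge2$, and $\theta\cdot\beta\le0$ for all $\beta\in\mathcal S$. Put $\gamma=\alpha-2\theta$. Then
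\begin{equation}\label{eq-dom}
\gamma\cdot\beta\ge0\quad\text{for all positive }\beta\in\Delta_\q .
\end{equation}

The coordinates of a root of $\Delta$ are at most $6$. Together with \eqref{eq-dom}, this shows that $\gamma_{j,\xi,t}\ge\gamma_{j,\xi,t+1}$ for all columns. Parities are unchanged, so $\gamma$ is an orthogonal datum. The differences $\alpha^2-\gamma^2=4\alpha\cdot\theta+8$ and $d(\alpha)-d(\gamma)$ are bounded by an absolute constant, and the rank drops by at least $4$. For $c_0$ large, we get $d(\gamma)\ge c_0\rk\gamma$ and $\gamma^2\ge n$.

It remains to show that $\gamma\in\Sigma_\q$. Reflect $\gamma$ successively in simple roots of $\Delta$ with which it has negative product. By \eqref{eq-dom}, each such root $e$ has $\q^e\ne1$, and \eqref{eq-dom} persists after the reflection. These reflections therefore preserve membership of $\Sigma_\q$, with $\q$ transformed accordingly \cite{CBS}. We reach a vector $w\gamma\le\gamma$ whose product with every simple root of $\Delta$ is nonnegative.

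Since $\alpha$ lies in the fundamental region, we have $w\alpha\ge\alpha$, and so $\alpha-w\gamma\le2w\theta$. The coordinates of $\alpha-w\gamma$ are thus at most $12$. Hence $w\gamma$ also has nonnegative product with the simple roots outside $\Delta$, and it lies in the fundamental region. Lemma \ref{lem-fund} gives $\gamma\in\Sigma_\q$, and Lemma \ref{lem-double} with $\rho=\theta$ completes the proof.\qed

\section{Applications}\label{s-app}

\subsection{A criterion that does not involve the eigenvalues}
\begin{Cor}
Let $C_1,\dots,C_k$ be conjugacy classes of $G=\Or_n$ or $\Sp_n$, with representatives $A_j$, such that
\[
\prod_j\det A_j=1,\qquad\sum_j\min_{\xi}\rk(A_j-\xi)\ge2n,\qquad\sum_j\dim C_j\ge2\dim G+c_0n .
\]
Then they contain an irreducible tuple with product $1$.
\end{Cor}
\begin{proof}
The second condition says that $\kappa\ge0$. By \eqref{eq-H} and Lemma \ref{lem-fund} we have $\alpha\in\Sigma_\q$, so Theorem \ref{ThmA} applies.
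\end{proof}

\subsection{Solutions contained in no parabolic subgroup}
\begin{Thm}
Let $\alpha$ be an $\epsilon$-datum of rank $n$ with $d(\alpha)\ge c_0n$. The following are equivalent:
\begin{itemize}
\item[(i)] The classes $C_j$ contain a $G$-irreducible solution.
\item[(ii)] We have $\alpha=\gamma_0+\dots+\gamma_s$ for some $s\geq0$, where the $\gamma_i\in\Sigma_\q$ are pairwise orthogonal $\epsilon$-data, with $\gamma_i^2=-2$ and $d(\gamma_i)=0$ for $i>0$.
\end{itemize}
\end{Thm}
\begin{proof}
Assume (i), and write $\alpha=\sum\gamma_i$ as in Lemma \ref{lem-pre}. Comparing with the dimension of the moduli space of $\GL$-solutions gives $0\le d(\gamma_i)\le\gamma_i^2+2$. Since $\sum d(\gamma_i)=d(\alpha)>2n$, one of the vectors, say $\gamma_0$, has positive square. The form is negative definite on the hyperplane of vectors of rank zero, and hence also on $\gamma_0^\perp$. So $\gamma_i^2=-2$ and $d(\gamma_i)=0$ for $i>0$.

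Assume (ii). Then $d(\gamma_0)=d(\alpha)$, so $\gamma_0$ is solvable by Theorem \ref{ThmA}. For $i>0$, there is a unique irreducible local system with vector $\gamma_i$, and by uniqueness it is self-dual. Its sign is $\epsilon$, because for the opposite sign \eqref{eq-d} would give dimension $-2$. These local systems are pairwise nonisomorphic, since their vectors are orthogonal and have nonzero squares. Their orthogonal sum is $G$-irreducible.
\end{proof}

\end{document}
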